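\documentclass[12pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\N}{\mathbb N}
\newcommand{\R}{\mathbb R}
\newcommand{\EE}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\eps}{\varepsilon}

\title{On products of sets of given density}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Bettin, Bordignon, and Fazzari obtained sets of density one with a small product set by keeping only integers with many prime factors. We prove that, for finite sets, this construction is extremal up to a constant factor. As a consequence we find the order of magnitude of the smallest product set of two subsets of $[1,N]$, or of arbitrary progressions of length $N$, when their density is fixed, when it is $(\log N)^{-\kappa}$, and when it is $1-(\log N)^{-\kappa}$ with $\kappa$ different from one critical value. Even for fixed density, only the exponent of $\log N$ was known. We also extend Ford's lower bound for the multiplication table to all arithmetic progressions.
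\end{abstract}

\maketitle

\section{Introduction}
The best known question on the size of a product set $A\cdot B:=\{ab: a\in A,\ b\in B\}$ is Erd\H{o}s' multiplication table problem, which concerns $M(N):=\#\{ab: a,b\le N\}$. Let
$$\phi(z):=z\log z-z+1,\qquad \lambda_0:=\frac1{\log 4},\qquad \theta:=\phi(\lambda_0)=\frac{\phi(2\lambda_0)}2=0.04303\dots$$
Improving on Erd\H{o}s~\cite{Erdos} and Tenenbaum~\cite{Ten84}, Ford~\cite{Ford} proved that
\begin{equation}\label{ford}
M(N)\asymp\frac{N^2}{(\log N)^{2\theta}(\log\log N)^{3/2}}.
\end{equation}

One would like to know how large $A\cdot B$ must be when only the sizes of $A$ and $B$ are given. For infinite sets this was asked by Hegyv\'ari, Hennecart, and Pach~\cite{HHP}. Bettin, Koukoulopoulos, and Sanna~\cite{BKS} showed, with an explicit rate, that natural density one is preserved under products. Bettin, Bordignon, and Fazzari~\cite{BBF} then limited the possible rates by deleting the integers that have few prime factors in certain ranges.

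The proof in~\cite{BKS} uses factorizations with one very small factor. These give few entries of a finite table, and the finite problem, which is the subject of this paper, behaves differently. Let
$$m_N(\alpha,\beta):=\min\big\{|A\cdot B| : A,B\subseteq\{1,\dots,N\},\ |A|\ge\alpha N,\ |B|\ge\beta N\big\}.$$
Let $m_N^*(\alpha,\beta)\le m_N(\alpha,\beta)$ be the same minimum when $A$ and $B$ may lie in any two arithmetic progressions of $N$ positive integers. Pomerance and S\'ark\"ozy~\cite{PS} proved that
$$m_N(\alpha,\alpha)=N^2(\log N)^{1-\log4+o(1)}$$
for fixed $\alpha\in(0,1)$. Xu and Zhou~\cite{XZ} obtained the same estimate for $m_N^*$. They also proved a conjecture of Elekes and Ruzsa~\cite{ER} by showing that $|P\cdot P|\ge N^2(\log N)^{-2\theta}(\log\log N)^{-7-o(1)}$ for every progression $P$ of length $N$, and they end their paper with conjectures on both problems. The opposite question, of making $A\cdot A$ large, is studied in~\cite{Ford2}.

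Our main result is an inequality of Brunn--Minkowski type, in which the extremal sets consist of the integers with the most prime factors. Let $\omega(n)$ be the number of distinct prime factors of $n$, and put
$$\Pi_k(X):=\#\{n\le X:\omega(n)\ge k\},\qquad L:=\log\log N.$$

\begin{theorem}\label{main}
Let $\eps>0$ and let $N$ be large in terms of $\eps$. Let $P,Q\subseteq\N$ be arithmetic progressions with $N_1,N_2\in[N,N^{1/\eps}]$ terms, and let $k,l$ be integers with $(\lambda_0+\eps)L\le k,l\le L/\eps$. If $A\subseteq P$ and $B\subseteq Q$ satisfy
$$|A|\ge\Pi_k(N_1),\qquad |B|\ge\Pi_l(N_2),$$
then
\begin{equation}\label{bm}
|A\cdot B|\gg_\eps\Pi_{k+l}(N_1N_2).
\end{equation}
The two sides have the same order when $A=\{n\le N_1:\omega(n)\ge k\}$ and $B=\{n\le N_2:\omega(n)\ge l\}$.
\end{theorem}

The constant $\lambda_0$ cannot be lowered. Indeed, if $k\sim\lambda L$ with $\lambda<\lambda_0$, then $\Pi_{2k}(N^2)$ exceeds $M(N)$ by a power of $\log N$. Together with a separate argument for that range, Theorem~\ref{main} gives the following explicit answer, where $\Phi$ is the standard normal distribution function.

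\begin{theorem}\label{orders}
For fixed $\alpha,\beta\in(0,1)$ we have
\begin{equation}\label{fixed}
m_N^*(\alpha,\beta)\asymp m_N(\alpha,\beta)\asymp\frac{N^2}{(\log N)^{\log4-1}}\cdot\frac{2^{(\Phi^{-1}(\alpha)+\Phi^{-1}(\beta))\sqrt{\log\log N}}}{\sqrt{\log\log N}}.
\end{equation}
Now fix $\kappa>0$. Suppose either that $\alpha=(\log N)^{-\kappa}$ and $\lambda>1$, or that $\alpha=1-(\log N)^{-\kappa}$, $\kappa<\theta$ and $\lambda<1$, where in both cases $\phi(\lambda)=\kappa$. Then
\begin{equation}\label{power}
m_N^*(\alpha,\alpha)\asymp m_N(\alpha,\alpha)\asymp\frac{N^2}{(\log N)^{\phi(2\lambda)}}\,(\log\log N)^{\frac12+\frac{\log2}{\log\lambda}}.
\end{equation}
Finally, if $\alpha=1-(\log N)^{-\kappa}$ with $\kappa>\theta$, then
\begin{equation}\label{full}
m_N^*(\alpha,\alpha)\asymp M(N)\qquad\text{and}\qquad m_N(\alpha,\alpha)\sim M(N).
\end{equation}
\end{theorem}

In particular, $|P\cdot Q|\gg M(N)$ for any two progressions of length $N$. By monotonicity we also get $m_N(\alpha,\alpha)=N^2(\log N)^{-2\theta+o(1)}$ at the transition $\alpha=1-(\log N)^{-\theta}$, but we do not determine the order of magnitude there.

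The inequality~\eqref{bm} can be iterated, and its proof describes the nearly extremal sets.

\begin{corollary}\label{cor}
{\rm(a)} Fix $s\ge2$ and $\alpha_1,\dots,\alpha_s\in(0,1)$. The minimum of $|A_1\cdots A_s|$ over all $A_i\subseteq\{1,\dots,N\}$ with $|A_i|\ge\alpha_iN$ is
$$\asymp N^s(\log N)^{-\phi(s)}L^{-1/2}\,s^{(\Phi^{-1}(\alpha_1)+\dots+\Phi^{-1}(\alpha_s))\sqrt L}.$$
{\rm(b)} Fix $\alpha,\beta\in(0,1)$. Let $A,B\subseteq\{1,\dots,N\}$ have $\lceil\alpha N\rceil$ and $\lceil\beta N\rceil$ elements, and suppose that $|A\cdot B|\le\Lambda\, m_N(\alpha,\beta)$ with $\Lambda\ge2$. Then $A$ differs from $\{n\le N:\omega(n)\ge L-\Phi^{-1}(\alpha)\sqrt L\}$ in $O(N\log\Lambda/\sqrt L)$ elements.
\end{corollary}

\subsection{Sketch of the argument}
Suppose that $P=Q=\{1,\dots,N\}$, and call $\{n\le N:\omega(n)=k\}$ the $k$-th layer. The hypothesis says that the elements of $A$ with at most $k$ prime factors are at least as many as this layer. If $a$ and $b$ have $k$ and $l$ prime factors, then these primes can be redistributed between two such factors in $\binom{k+l}{k}$ ways, and one expects a proportion $1/\log N$ of them to give factors of the right size. Dividing the product of the sizes of the two layers by $\binom{k+l}k/\log N$ gives the right side of~\eqref{bm}.

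The difficulty is that $A$ may be a thin and atypical part of a lower layer. We first discard the elements with too many small prime factors, as in~\cite{Ten84,Ford}, measuring the excess against $k$ and not against their own layer. We then bound the number of redistributions in one of two ways.
\begin{itemize}
\item[(I)] If $l^2<(k+l)L$, we fix $a$ and compute a first moment over $b$. Nothing is lost when $A$ is thin.
\item[(II)] Otherwise we show that all moments over the pair $(a,b)$ have the expected size, and use a high one.
\end{itemize}
The second computation is modelled on the study of the Erd\H{o}s--Hooley function in~\cite{HT} and on the flags of subspaces in~\cite{FGK}. To pass to progressions, we dispose of those with large elements by an energy bound, as in~\cite{XZ}. For the others we show that $\omega$ is, up to a small error, stochastically smaller than on an initial interval.

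\subsection{Notations}
The letters $p$ and $\varpi$ denote primes. We write $v_p(n)$ for the exponent of $p$ in $n$, $P^+(n)$ for the largest prime factor (with $P^+(1)=1$), $\tau$ for the divisor function, and $\varphi$ for Euler's function. We factor $n=n^\flat n^\sharp$, where $n^\flat$ is the product of the primes with $v_p(n)=1$, so that $n^\sharp$ is squarefull. We put $\pi_k(X):=\#\{n\le X:\omega(n)=k\}$. The symbols $O,\ll,\asymp$ have their usual meaning, and $c$ is a small positive constant that may change at each occurrence. All constants may depend on $\eps$ and on the other fixed parameters.

\section{Lemmata}

We may assume that $\eps<1/10$. Throughout we put
$$C_0:=6\phi(1/\eps)+6,\qquad y:=N^{1/L^2},\qquad x:=N^{2/\eps},\qquad x_T:=x^{e^{-T}},$$
where $T$ is always an integer in $[0,L]$. We often use that $\sum\tau(g)^C/g$, taken over squarefull $g$, converges for every $C$. The usual bound for Poisson probabilities gives
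\begin{equation}\label{poisson}
\frac{S^i}{i!}\ll\frac{z^{-i}e^{zS}}{\sqrt{1+S}}\qquad(S\ge0,\ i\ge0,\ z\asymp1).
\end{equation}

\begin{lemma}\label{layers}
Let $N\le X\le N^{O(1)}$ and let $j=zL$ be an integer with $z\asymp1$. Then
\begin{equation}\label{ss}
\pi_j(X)\asymp Xe^{-\phi(z)L}L^{-1/2}.
\end{equation}
If $z\ge5/4$ and $s\ge1$ is fixed, then only $O(\pi_j(X))$ integers $n\le X$ satisfy $\sum_p\min\{v_p(n),s\}\ge j$. In particular $\Pi_j(X)\asymp\pi_j(X)$.
\end{lemma}

\begin{proof}
The first claim is the Sathe--Selberg theorem~\cite[Ch.~II.6]{Ten} combined with Stirling's formula. The Hardy--Ramanujan inequality states that
\begin{equation}\label{hr}
\pi_i(Y)\ll\frac{Y}{\log Y}\frac{(\log\log Y+O(1))^{i-1}}{(i-1)!}\qquad(i\ge1).
\end{equation}
With~\eqref{poisson}, it gives $\Pi_i(Y)\ll Ye^{(z-1)L}z^{-i}L^{-1/2}$ for all integers $i$ and $\sqrt X\le Y\le X$. An integer $n$ as in the statement has $\omega(n^\flat)\ge j-s\omega(n^\sharp)$. We sum over $g=n^\sharp\le\sqrt X$, and note that $O(X^{3/4})$ integers $n\le X$ have $n^\sharp>\sqrt X$.
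\end{proof}

If $n=a_1\cdots a_s$, then $\sum_p\min\{v_p(n),s\}\ge\omega(a_1)+\dots+\omega(a_s)$. Thus Lemma~\ref{layers} proves the upper bound in the last assertion of Theorem~\ref{main}, and its analogue for $s$ factors.

We call a progression $P\subseteq\N$ \emph{reduced} if its terms are coprime to its difference, and we call $\max P/|P|$ its \emph{spread}. Every progression is a dilate of a reduced one. The next lemma is a version for two sets of~\cite[Lemma 3.2]{XZ}.

\begin{lemma}\label{energy}
Let $P,Q$ be reduced progressions with $N_1,N_2$ terms, one of which has spread at least $H\ge1$. Let $A\subseteq P$ and $B\subseteq Q$. The number of solutions of $ab=a'b'$ with $a,a'\in A$ and $b,b'\in B$ is at most
$$2|A||B|+O\big(N_1N_2H^{-1/3}\log(2N_1N_2H)\big).$$
\end{lemma}

\begin{proof}
Assume $N_1\ge N_2$. For coprime $u\ne v$, let $r_A$ count the pairs $(a,a')\in A^2$ with $a/a'=u/v$, and define $r_B$ likewise. There are $\sum_{u,v}r_Ar_B$ solutions with $a\ne a'$. Let $n=\max\{u,v\}$ and let $q$ be the difference of $P$. A pair counted by $r_A$ is $(ut,vt)$, where $t$ lies in one reduced class modulo $q$ and in an interval of length $q(N_1-1)/n$. Hence $r_A\le1+(N_1-1)/n$. Moreover, $r_A>0$ implies $q\mid u-v$ and $|u-v|/n\le qN_1/\max P$. The same holds for $B$, so for each $n$ at most $2n/H$ pairs $(u,v)$ have $r_Ar_B>0$.

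Put $V=N_2H^{1/3}$. If $n\le V$, then $r_Ar_B\le4N_1N_2H^{2/3}/n^2$, and these terms are absorbed by the error term. If $n>V$, then $r_B\le1$ and $r_Ar_B\le\min\{r_A,r_B\}+r_BN_1/V$. These terms sum to at most $\min\{|A|,|B|\}^2+N_1N_2^2/V$.
\end{proof}

We call $P$ \emph{tame} if it is reduced, $N\le|P|\le N^{1/\eps}$, and its spread is at most $(\log N)^{C_0}$. In the rest of this section $P$ is tame, with $N_1$ terms and difference $q$. Then $q\le2(\log N)^{C_0}$, and so
$$\omega(q)=o(L),\qquad e^E\asymp\frac q{\varphi(q)}\ll\log L,\qquad\text{where }E:=\sum_{p\mid q}\frac1p.$$
For $s\ge0$ let $P_s:=\{\min P+qn:2^{-s-1}N_1\le n<2^{-s}N_1\}$. Any two elements of $P_s$ have ratio less than $2$. We call $a\in P$ \emph{good} if it lies in some $P_s$ with $2^s\le(\log N)^{C_0}$, if $a^\sharp\le(\log N)^{4C_0}$, and if its largest $y$-smooth divisor is at most $N^{1/4}$.

We use the classical device of extracting a prime factor with a logarithmic weight. A \emph{marking} of $a$ is a pair $(d,p)$ with $a=dp$, $p>y$ and $p\nmid d$. Its \emph{weight} is $w(p):=\log p/\log N$, and $w(\cA)$ denotes the total weight of a set $\cA$ of markings. Put
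$$W(d):=\frac{e^EN_1}{d\log N}\quad\text{if $d\le x$ and $(d,q)=1$},\qquad W(d):=0\quad\text{otherwise}.$$

\begin{lemma}\label{mark}
All but $O(N_1(\log N)^{-C_0})$ elements of $P$ are good, and the markings of a good element have total weight $\asymp1$. For given $d$ and $s$, the markings $(d,p)$ of good elements of $P_s$ have total weight $O(2^{-s}W(d))$.
\end{lemma}

\begin{proof}
The number of $n\le X$ with $n^\sharp>G$ is $O(X/\sqrt G)$. By~\cite[Theorem 07]{HT}, the number of $n\le X$ whose largest $y$-smooth divisor exceeds $v\ge y$ is $O(Xe^{-c\log v/\log y})$. Taking $X=\max P$ gives the first claim. The second is clear from the definition of a good element.

For the third we may assume $(d,q)=1$ and $Y:=\max P/d>y$. The prime $p\le Y$ lies in one class modulo $q$ and in an interval of length $q2^{-s}N_1/d\ge q\sqrt Y$. By the Brun--Titchmarsh inequality there are $O(2^{-s}e^EN_1/(d\log Y))$ such primes.
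\end{proof}

We shall count the squarefull part of an integer as a number of additional small primes. For $d\le x$ let
$$h(d):=\Big\lceil\frac6\eps\log\tau(d^\sharp)\Big\rceil,\qquad f_T(d):=h(d)+\#\{p\le x_T:p\mid d^\flat\},\qquad f(d):=f_0(d).$$
Then $f(d)\ge\sum_p\min\{v_p(d),2\}$. Given $\lambda\in[\lambda_0,1/\eps]$, we define
$$U(i):=N_1e^{(\lambda-1)(L-E)}\lambda^{-i}L^{-1/2}.$$

\begin{lemma}\label{count}
Uniformly for $0<\rho\le\lambda$, $0\le T\le L$ and all integers $i$, we have
$$\sum_{f_T(d)=i}W(d)\,2^{h(d)}\rho^{f(d)-f_T(d)}\ll U(i)\,e^{-(\lambda-\rho)T}(T+1)^{O(1)}.$$
\end{lemma}

\begin{proof}
Let $S_1$ and $S_2$ be the sums of $1/p$ over the primes $p\nmid q$ in $[2,x_T]$ and in $(x_T,x]$. Then $S_1+S_2=L-E+O(1)$. Also $S_2=T+O(\log(T+2))$, because $q$ has no prime factor above $x_T$ if $T\le L/2$. In particular $1+S_1\gg L/(T+1)$. Summing over $g=d^\sharp$ and using~\eqref{poisson}, we bound the left side by
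$$\frac{e^EN_1}{\log N}\sum_{h(g)\le i}\frac{2^{h(g)}}g\frac{S_1^{i-h(g)}}{(i-h(g))!}\,e^{\rho S_2}\ll\frac{e^EN_1}{\log N}\frac{\lambda^{-i}e^{\lambda S_1+\rho S_2}}{\sqrt{1+S_1}}\sum_g\frac{(2\lambda)^{h(g)}}g.$$
The last sum, over squarefull $g$, converges.
\end{proof}

A shift of $k$ by an unbounded amount changes the order of magnitude in~\eqref{bm}. We therefore need the following comparison, in which no constant factor is lost.

\begin{lemma}\label{compare}
Let $\xi$ be a sum of independent Bernoulli variables with means $1/p$, for $p\mid q$. Then, for every integer $k$,
$$\#\{n\le N_1:\omega(n)\le k\}\le\EE\,\#\{a\in P:\omega(a)\le k-\xi\}+O(N_1L^3/\log N).$$
\end{lemma}

\begin{proof}
Put $\eta=L^3/\log N$ and $G(d)=N_1/(d\log(N_1/d))$. Let $\cD$ be the set of $d$ with $d\max\{P^+(d),y\}\le N_1/\log N$. If $d\in\cD$ and $dp>N_1/\log N$, then $p$ exceeds both $P^+(d)$ and $y$. Suppose also that $(d,q)=1$. The primes $p$ with $dp\in P$ and $dp>N_1/\log N$ are those in a certain reduced class modulo $q$ and in an interval of length $(1+O(\eta))qN_1/d$. On this interval $\log p=(1+O(\eta))\log(N_1/d)$. By the Siegel--Walfisz theorem there are $(1+O(\eta))G(d)q/\varphi(q)$ of them. Hence, for every $j$,
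\begin{equation}\label{sw}
\sum_{\substack{d\in\cD,\ (d,q)=1\\ \omega(d)<j}}G(d)\le(1+O(\eta))\frac{\varphi(q)}q\,\#\{a\in P:\omega(a)\le j\}.
\end{equation}

Now let $N_1/\log N<n\le N_1$ and $p=P^+(n)$, and suppose that $n/p\notin\cD$. Then either $p<y\log N$, or $\varpi p\mid n$ for a prime $\varpi$ with $y<\varpi\le p<\varpi\log N$. The first case accounts for $O(N_1e^{-cL^2})$ integers, and the second for $\ll N_1\sum_{\varpi>y}L/(\varpi\log\varpi)\ll\eta N_1$. The prime number theorem therefore gives
$$\#\{n\le N_1:\omega(n)\le k\}\le(1+O(\eta))\sum_{d\in\cD,\ \omega(d)<k}G(d)+O(\eta N_1).$$
Write $d=d_1d_2$, where all prime factors of $d_1$ divide $q$ and $(d_2,q)=1$. Then $d_2\in\cD$ and $G(d)\le(1+\log d_1/\log y)G(d_2)/d_1$. We sum over $d_2$ by~\eqref{sw}, with $j=k-\omega(d_1)$. Under the probability weights $\varphi(q)/(qd_1)$, the variable $\omega(d_1)$ has the law of $\xi$, and $\log d_1$ has mean at most $\log q\ll L$. The lemma follows.
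\end{proof}

\section{Proof of Theorem~\ref{main}}

We may assume that $P,Q$ are reduced and that $k\ge l$. Put
$$\lambda=\frac kL,\quad\mu=\frac lL,\quad\sigma_1=\frac\lambda{\lambda+\mu},\quad\sigma_2=\frac\mu{\lambda+\mu},\quad R(i,j):=\frac{\sigma_1^{-i}\sigma_2^{-j}}{\sqrt L\,\log N}.$$
Then $\eps/3\le\sigma_2\le\sigma_1\le e^{-\eps/3}$. By Lemma~\ref{layers},
\begin{equation}\label{target}
\Pi_{k+l}(N_1N_2)\asymp\pi_k(N_1)\pi_l(N_2)/R(k,l).
\end{equation}
Since $\sigma_1\sigma_2\le1/4$, we have $R(k,l)\ge1$. Also $|A||B|\gg N_1N_2(\log N)^{-2\phi(1/\eps)}/L$ by~\eqref{ss}. If $P$ or $Q$ is not tame, then Lemma~\ref{energy} with $H=(\log N)^{C_0}$ and the Cauchy--Schwarz inequality give $|A\cdot B|\gg|A||B|$, which implies~\eqref{bm}.

From now on both progressions are tame. We write $q',E',W',U'$ for the quantities attached to $Q$ and $\mu$. Let $A(i)$ be the number of good $a\in A$ with $\omega(a)\le i$, and define $B(j)$ in the same way. By~\eqref{target}, the theorem follows from the next two propositions.

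\begin{proposition}\label{threshold}
There is an integer $k'$ with $k/2\le k'\le k+O(1)$ such that $A(k')\gg\pi_k(N_1)+U(k')$. The corresponding statement holds for $B$.
\end{proposition}

\begin{proof}
Suppose first that $\lambda\le2$, so that $\pi_k(N_1)\gg N_1/\sqrt{\log N}$. By hypothesis $|P\setminus A|\le\#\{n\le N_1:\omega(n)<k\}$. Lemmas~\ref{mark} and~\ref{compare} then give $\EE A(k-\xi)\ge\pi_k(N_1)/2$. On the other hand,
$$\EE\,U(k-\xi)\asymp\pi_k(N_1)e^{(1-\lambda)E}\prod_{p\mid q}\Big(1+\frac{\lambda-1}p\Big)\le\pi_k(N_1).$$
So we can take $k'=k-\xi$ for some value $\xi\le\omega(q)$.

If $\lambda>2$, then $U(k)\ll\pi_k(N_1)$. By Lemmas~\ref{mark} and~\ref{count}, the number of good $a\in P$ with $\omega(a)>k+C$ is $\ll\sum_{i\ge k+C}U(i)\ll2^{-C}\pi_k(N_1)$. As $|A|\ge\pi_k(N_1)$, we can take $k'=k+C$ for a large constant $C$.
\end{proof}

\begin{proposition}\label{key}
Let $k/2\le k'\le2k$ and $l/2\le l'\le2l$. If $A(k')\gg U(k')$ and $B(l')\gg U'(l')$, then
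$$|A\cdot B|\gg A(k')B(l')/R(k',l').$$
\end{proposition}

The rest of this section is the proof of Proposition~\ref{key}.

\subsection{Discarding irregular elements}
Write $\bar\lambda=(\lambda-1)/\log\lambda$ and $\bar\mu=(\mu-1)/\log\mu$. If $\mu\sigma_2\ge1$, then $\mu\ge2$ and $\lambda\le\mu^2-\mu<e^{\mu-1}$, whence
$$(\bar\lambda+\bar\mu)\log\frac1{\sigma_1}\ge\frac{(\lambda+\mu-2)\sigma_2}{\log\lambda}\ge\frac{\mu-1}{\log\lambda}>1.$$
By compactness, there is $c_0=c_0(\eps)>0$ such that we are in one of the following cases, each of which comes with a choice of slopes $\nu,\nu'$.
\begin{itemize}
\item[(I)] $\mu\sigma_2\le1-c_0$. Here we put $\nu=\nu'=\lambda_0+\eps/2$.
\item[(II)] $\mu\ge3/2$ and $\gamma:=\sigma_1e^{1/(\nu+\nu')}\le1-c_0$, where $\nu=(1-c_0)\bar\lambda$ and $\nu'=(1-c_0)\bar\mu$.
\end{itemize}
Let $\rho=\nu$ in case (I) and $\rho=1$ in case (II). In both cases $\rho\le\min\{1,\lambda\}$ and
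\begin{equation}\label{slope}
\nu\log(\lambda/\rho)\le\lambda-\rho-c,
\end{equation}
and the same is true with $\mu,\nu'$ in place of $\lambda,\nu$.

The markings $(d,p)$ of the elements counted by $A(k')$ have total weight $\asymp A(k')$. We claim that, for some $K=k'+O(1)$, at least half of this weight is carried by markings with
\begin{equation}\label{reg}
f_T(d)\le K-\nu T\qquad(0\le T\le L).
\end{equation}
We use Lemmas~\ref{mark} and~\ref{count} twice. A marking with $f(d)=i>k'$ has $h(d)\ge i-k'$, so such markings have weight $O((2\lambda)^{k'-i}U(k'))$. Hence those with $f(d)>K_1:=k'+C_1$ carry at most a quarter of the weight if $C_1$ is large. Next let $K=K_1+C_2$. If $f(d)\le K_1$ and~\eqref{reg} fails at $T$, then $f_T(d)=K_1-v$ with $0\le v<\nu T-C_2$, and $f(d)-f_T(d)\le v$. For given $T$ and $v$, these markings have weight
$$\ll U(K_1)(\lambda/\rho)^ve^{-(\lambda-\rho)T}(T+1)^{O(1)}\ll U(K_1)e^{-cT}$$
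by~\eqref{slope}. Summing over $v$ and over $T>C_2/\nu$ proves the claim, if $C_2$ is large.

By the pigeonhole principle there are integers $u,s\ge0$ such that the set $\cA$ of our markings which satisfy~\eqref{reg}, $f(d)=K-u$ and $dp\in P_s$ has weight $\gg A(k')(1+u)^{-2}(1+s)^{-2}$. This weight is also $\ll2^{-s}U(K-u)\ll2^{-s}\lambda^uA(k')$, so $s\ll1+u$. In the same way we obtain a set $\cB$ of markings $(d',p')$ of elements of $B$, with parameters $K',\nu',u'$. Thus
\begin{equation}\label{mass}
w(\cA)\gg A(k')(1+u)^{-4},\qquad w(\cB)\gg B(l')(1+u')^{-4}.
\end{equation}

\subsection{Reduction to a moment estimate}
For a pair in $\cA\times\cB$, let $Z$ be the number of pairs in $\cA\times\cB$ with the same values of $p$, $p'$ and $dd'$. Then
$$\sum_{\cA\times\cB}\frac{w(p)w(p')}Z\le\sum_{n\in A\cdot B}\ \sum_{p,p'\mid n}w(p)w(p')\ll|A\cdot B|.$$
Let $\EE$ now denote the average over $\cA\times\cB$ with weights $w(p)w(p')$, and put $R=R(K,K')\asymp R(k',l')$. By Jensen's inequality and~\eqref{mass}, it suffices to show that
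\begin{equation}\label{moment}
(\EE Z^r)^{1/r}\ll e^{-c(u+u')}R
\end{equation}
for some positive integer $r\ll1$.

For $\zeta\in\R$, let $\Delta_\zeta(d,d')$ count the pairs of divisors $t\mid d^\flat$, $t'\mid d'^\flat$ such that
\begin{gather}
|\log(t'/t)-\zeta|\le1,\label{window}\\
-h(d')\le\omega(t')-\omega(t)\le h(d).\label{balance}
\end{gather}
We claim that
\begin{equation}\label{fibre}
Z\le\sum_{g\mid d^\sharp,\ g'\mid d'^\sharp}\Delta_{\log(g/g')}(d,d').
\end{equation}
Indeed, let $(d_1,p),(d_1',p')$ be counted by $Z$. In lowest terms we have $d_1/d=d'/d_1'=t'g'/(tg)$, with divisors $t,g,t',g'$ as above. This ratio lies in $(1/2,2)$, which gives~\eqref{window}. As $d_1$ is a multiple of $(d^\flat/t)t'$, we have $\omega(d^\flat)-\omega(t)+\omega(t')\le f(d_1)=f(d)$. This is the upper bound in~\eqref{balance}, and the lower bound is symmetric.

Put $D=h(d)+h(d')$. By the definition of $h$, the number of terms in~\eqref{fibre} is
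\begin{equation}\label{tau}
\tau(d^\sharp)\tau(d'^\sharp)\le\sigma_1^{-D/2}.
\end{equation}
We view $(t,t')$ as a redistribution of the primes of $d^\flat$ and $d'^\flat$ between two factors, a common prime being listed twice. The first factor receives the primes of $d^\flat/t$ and of $t'$. Suppose that only the primes up to $x_T$ may move, that there are $J$ of them, and that the first factor receives $i$ of these. Then $J+D=f_T(d)+f_T(d')$, and~\eqref{balance} says that $i\le f_T(d)$ and $J-i\le f_T(d')$. So $i$ takes at most $D+1$ values, and each of them satisfies
\begin{equation}\label{prob}
\sigma_1^i\sigma_2^{J-i}\ge\sigma_1^{f_T(d)-D}\sigma_2^{f_T(d')}.
\end{equation}
We shall combine this with the bound $\binom Ji\sigma_1^i\sigma_2^{J-i}\ll(J+1)^{-1/2}$.

\subsection{Proof of Equation \texorpdfstring{\eqref{moment}}{} in case (I)}
We take $r=1$. Fix $(d,p)\in\cA$, and let $\Sigma$ be the sum of the right side of~\eqref{fibre}, with weight $W'(d')$, over the integers $d'$ which occur in $\cB$. By Lemma~\ref{mark} and~\eqref{mass}, it is enough to prove that $\Sigma\ll e^{-c(u+u')}U'(K')R$.

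Let $T_0=\lfloor L-2\log L\rfloor$. We split $\Sigma$ according to the largest $T\le T_0$ such that $\max\{t,t'\}\le x_T$, and according to $v'=K'-f_T(d')$. Put also $v=K-f_T(d)$. By~\eqref{reg},
\begin{equation}\label{vv}
v\ge\max\{u,\nu T\},\qquad v'\ge\max\{u',\nu T\}.
\end{equation}
Since $J+D+v+v'=K+K'\gg L$, we have $(J+1)(1+D+v+v')\gg L$. Hence, by~\eqref{tau} and~\eqref{prob}, the number of $(g,g',t,t')$ that satisfy~\eqref{balance} with $P^+(tt')\le x_T$ is, for each $d'$,
$$\ll\frac{(D+1)\sigma_1^{D/2}}{\sqrt{J+1}}\,\sigma_1^{v-K}\sigma_2^{v'-K'}\ll Y:=(1+v+v')\sigma_1^v\sigma_2^{v'}R\log N.$$

Suppose that $T<T_0$. Then $\max\{t,t'\}>x_{T+1}\ge e^{L^2}$. Our elements are good, so $\log(g/g')\ll L$. Thus~\eqref{window} gives $\log t'\gg e^{-T}\log N$, that is,
$$1\ll\frac{e^T}{\log N}\sum_{\varpi\mid t'}\log\varpi.$$
We insert this and write $t'=\varpi t''$ and $d'=\varpi d''$, so that $W'(d')=W'(d'')/\varpi$. For each $d''$ that occurs there are $O(Y)$ choices of $(g,g',t,t'')$. Given these,~\eqref{window} confines $\log\varpi$ to an interval of length $2$, on which $\sum\log\varpi/\varpi\ll1$. The contribution of $(T,v')$ to $\Sigma$ is therefore
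$$\ll\frac{e^TY}{\log N}\sum_{d''}W'(d''),$$
where $f_T(d'')=K'-v'-1$ and $f(d'')-f_T(d'')\le v'$. Put $\mu_+=\max\{\mu,1\}$. By Lemma~\ref{count} with $\rho=\min\{\mu,1\}$, the last sum is
$$\ll U'(K')\mu_+^{v'}e^{-(\mu_+-1)T}(T+1)^{O(1)}.$$
If $T=T_0$, we ignore~\eqref{window} and sum over $d'$ directly. This gives the same bound, because then $1\ll(T+1)^2e^T/\log N$. Altogether,
$$\Sigma\ll U'(K')R\sum_T(T+1)^{O(1)}e^{(2-\mu_+)T}\sum_{v'}(1+v+v')\sigma_1^v(\mu_+\sigma_2)^{v'}.$$
Both $\sigma_1$ and $\mu_+\sigma_2$ are at most $1-c$. Fix $\eta>0$ with $(1-\eta)\nu>\lambda_0$. By~\eqref{vv}, the inner sum is $\ll e^{-c(u+u')}(\sigma_1\sigma_2\mu_+)^{(1-\eta)\nu T}$. Since $\sigma_1\sigma_2\le1/4$ and $\mu_+^\nu\le e^{\mu_+-1}$, we conclude that
$$\Sigma\ll e^{-c(u+u')}U'(K')R\sum_T(T+1)^{O(1)}\big(e\,4^{-(1-\eta)\nu}\big)^T\ll e^{-c(u+u')}U'(K')R.$$

\subsection{Proof of Equation \texorpdfstring{\eqref{moment}}{} in case (II)}
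Choose $r\ll1$ with $\gamma^{r/4}\lambda\le1$. We fix $d^\sharp$, $d'^\sharp$ and $\zeta$, and estimate
$$\Sigma:=\sum_{d,d'}W(d)W'(d')\Delta_\zeta(d,d')^r,$$
where $d,d'$ run over the integers occurring in $\cA,\cB$ with these squarefull parts. The numbers $D$ and $J=K+K'-u-u'-D$ are now fixed. List the primes of $d^\flat$ and $d'^\flat$ as $p_1\ge\dots\ge p_J$, with ties broken in favour of $d$, and put $p_{J+1}=2$. If $p_n\le x_T$, then $f_T(d)+f_T(d')\ge J-n+1+D$, and~\eqref{reg} gives $(\nu+\nu')T\le n+u+u'$. Taking $T$ maximal, we get
\begin{equation}\label{size}
\frac1{\log p_n}\ll\frac{e^{(n+u+u')/(\nu+\nu')}}{\log N}\qquad(1\le n\le J+1).
\end{equation}

An $r$-tuple of redistributions is described by vectors $\mathbf e_1,\dots,\mathbf e_J\in\{0,1\}^r$, where $\mathbf e_n$ records which of them give $p_n$ to the first factor. Let $\mathbf 1=(1,\dots,1)$. Put $\mathbf v_n=\mathbf e_n-\mathbf 1$ if $p_n$ comes from $d$, and $\mathbf v_n=\mathbf e_n$ otherwise. Then~\eqref{window} gives
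\begin{equation}\label{linear}
\sum_{n\le J}\mathbf v_n\log p_n=\zeta\mathbf 1+O(1).
\end{equation}
Call $n$ a \emph{pivot} if $\mathbf v_n$ is not in the span of $\mathbf v_1,\dots,\mathbf v_{n-1}$. Let $n_1,\dots,n_r$ be the pivots in increasing order, followed by copies of $J+1$ if there are fewer than $r$. Let $d_*,d_*'$ be obtained from $d,d'$ by removing the primes at the pivots. We fix $n_1,\dots,n_r$, the integers $d_*,d_*'$, and, for each pivot, which of $d,d'$ its prime comes from. These data determine the origin of every $p_n$.

We first count the possible $(\mathbf e_n)$. Choose all entries independently, each equal to $1$ with probability $\sigma_1$, and reveal the vectors in order. Such a vector lies in a given affine subspace of codimension $j$ with probability at most $\sigma_1^j$, since $j$ of its coordinates are determined by the others (cf.~\cite{Odl}). If $n$ is not a pivot, then $\mathbf e_n$ must lie in an affine subspace of codimension $\#\{i:n_i>n\}$. So the pivots are the prescribed ones with probability $O(\sigma_1^{n_1+\dots+n_r})$. This event does not involve the vectors $\mathbf e_n$ with $n>n_r$. Conditionally on it,~\eqref{balance} therefore holds in all $r$ coordinates with probability $\ll(D+1)^r(J-n_r+2)^{-r/2}$. By~\eqref{prob} with $T=0$, the number of choices of $(\mathbf e_n)$ is
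$$\ll\sigma_1^{n_1+\dots+n_r}\bigg(\frac{(D+1)\,\sigma_1^{D+u+u'}\sigma_1^{-K}\sigma_2^{-K'}}{\sqrt{J-n_r+2}}\bigg)^r.$$

Now fix $(\mathbf e_n)$. The vectors $\mathbf v_n$ at the pivots are linearly independent and have entries in $\{0,\pm1\}$. Hence~\eqref{linear} confines the logarithm of each pivot prime to an interval of length $O(1)$. By Mertens' theorem and~\eqref{size}, the sum of the reciprocal of the product of the pivot primes is
$$\ll\prod_{i\le r}\frac{e^{(n_i+u+u')/(\nu+\nu')}}{\log N}.$$
Here the factors with $n_i=J+1$ may be included because they are $\gg1$, again by~\eqref{size}. We multiply the last two bounds and use $(J-n_r+2)(n_r+u+u'+D)\gg L$. The sum over the $n_i$ converges because $\gamma\le1-c_0$, and we obtain
$$\Sigma\ll\big(\sigma_1^{D/2}\gamma^{(u+u')/2}R\big)^r\sum_{d_*,d_*'}W(d_*)W'(d_*').$$
The integers $d_*,d_*'$ have the given squarefull parts, and they satisfy $f(d_*)=K-u+O(1)$ and $f(d_*')=K'-u'+O(1)$.

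Finally we apply H\"older's inequality in~\eqref{fibre}, use~\eqref{tau}, and sum over the squarefull parts. Lemmas~\ref{mark} and~\ref{count} give
$$w(\cA)w(\cB)\,\EE Z^r\ll\big(\gamma^{(u+u')/2}R\big)^r\lambda^{u+u'}U(K)U'(K').$$
By~\eqref{mass} and the choice of $r$, this implies~\eqref{moment}. Proposition~\ref{key} and Theorem~\ref{main} are proved.

\section{Proof of Theorem~\ref{orders} and Corollary~\ref{cor}}

\subsection{Proof of Equations \texorpdfstring{\eqref{fixed} and~\eqref{power}}{}}
Let $k$ and $l$ be the least integers with $\Pi_k(N)\le\alpha N$ and $\Pi_l(N)\le\beta N$. The integers up to $N$ with $\omega\ge k-1$ and with $\omega\ge l-1$ form admissible sets in the definition of $m_N(\alpha,\beta)$. So, whenever $k,l$ are in the range of Theorem~\ref{main}, that theorem and Lemma~\ref{layers} give
\begin{equation}\label{both}
m_N^*(\alpha,\beta)\asymp m_N(\alpha,\beta)\asymp N^2e^{-L\phi((k+l)/L)}L^{-1/2}.
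\end{equation}
The R\'enyi--Tur\'an theorem~\cite[Ch.~III.4]{Ten} states that $\Pi_j(N)/N=\Phi((L-j)/\sqrt L)+O(L^{-1/2})$ uniformly in $j$. For fixed $\alpha$ it gives
\begin{equation}\label{quantile}
k=L-\Phi^{-1}(\alpha)\sqrt L+O(1).
\end{equation}
Expanding $\phi$ at $2$ in~\eqref{both}, we obtain~\eqref{fixed}.

By~\eqref{ss} and~\eqref{hr}, we have $\Pi_j(N)\asymp\pi_j(N)$ for $j/L$ in a compact subset of $(1,\infty)$, and $N-\Pi_j(N)\asymp\pi_j(N)$ for $j/L$ in a compact subset of $(0,1)$. In both cases of~\eqref{power} it follows that $k\sim\lambda L$, where $\lambda>\lambda_0$, and that $\pi_k(N)\asymp N(\log N)^{-\kappa}$. Hence
$$k=\lambda L-\frac{\log L}{2\log\lambda}+O(1),\qquad L\phi\Big(\frac{2k}L\Big)=L\phi(2\lambda)-\frac{\log2\lambda}{\log\lambda}\log L+O(1),$$
and~\eqref{power} follows from~\eqref{both}.

\subsection{Proof of Equation \texorpdfstring{\eqref{full}}{}}
Take $\eps=1/20$. Let $P,Q$ be reduced progressions with $N$ terms, and let $A\subseteq P$ and $B\subseteq Q$ each omit at most $N(\log N)^{-\kappa}$ of them. By Lemma~\ref{energy} we may assume that $P,Q$ are tame. We first show that, for some fixed $\eta>0$,
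\begin{equation}\label{lost}
\#\big\{(a,b)\in(P\times Q)\setminus(A\times B):\omega(a)+\omega(b)\le(2\lambda_0+\eta)L\big\}=o(M(N)).
\end{equation}
By Lemma~\ref{mark}, $\sum_{a\in P}z^{\omega(a)}\le N(\log N)^{z-1+o(1)}$ for $0<z\le1$. For $r>1$, H\"older's inequality then gives
$$\sum_{a\in P\setminus A}\lambda_0^{\omega(a)}\le N(\log N)^{F(r)+o(1)},\qquad F(r):=-\kappa\Big(1-\frac1r\Big)+\frac{\lambda_0^r-1}r.$$
As $F(1)=\lambda_0-1$ and $F'(1)=\theta-\kappa<0$, we can fix $r$ with $F(r)=\lambda_0-1-c$. The same argument applies to $Q$. So the left side of~\eqref{lost} is at most
$$\lambda_0^{-(2\lambda_0+\eta)L}N^2(\log N)^{2\lambda_0-2-c+o(1)}=N^2(\log N)^{-2\theta-c+O(\eta)+o(1)}.$$
By~\eqref{ford}, this proves~\eqref{lost} for small $\eta$.

Suppose that $P=Q=\{1,\dots,N\}$. By Lemma~\ref{layers}, the pairs with $\omega(a)+\omega(b)>(2\lambda_0+\eta)L$ give $O(N^2(\log N)^{-\phi(2\lambda_0+\eta)})=o(M(N))$ products. With~\eqref{lost}, this shows that $m_N(\alpha,\alpha)\sim M(N)$.

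For general $P,Q$, let $\tau^*(n)$ be the largest size of a set of divisors of $n$ in which any two differ by a factor greater than $2$. Then $\tau^*(n)\ll\log 2n$ and $\tau^*(n_1n)\le\tau(n_1)\tau^*(n)$. Ford~\cite{Ford} proved that, for $100\le Y\le\sqrt X$, the number of $n\le X$ with a divisor in $(Y,2Y]$ is $\asymp X(\log Y)^{-2\theta}(\log\log Y)^{-3/2}$. We sum this over the powers $Y$ of $4$ and use partial summation, obtaining
$$\sum_{n\le N^{1/4}}\frac{\tau^*(n)}n\gg(\log N)^{2-2\theta}L^{-3/2}.$$
Put $E''=\sum_{p\mid qq'}1/p$, so that $e^{E''}\ll\log L$. By the inequality for $\tau^*(n_1n)$, restricting to squarefree $n$ coprime to $qq'$ loses a factor $O(e^{2E''})$. Let $z=2\lambda_0+\eta/2$. The terms with $\omega(n)>zL$ contribute
$$\ll z^{-zL}\log N\sum_{n\le N}\frac{z^{\omega(n)}}n\ll(\log N)^{2-\phi(z)},$$
which is negligible. Hence the set $\mathcal S$ of squarefree $n\le N^{1/4}$ with $(n,qq')=1$ and $\omega(n)\le zL$ satisfies
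\begin{equation}\label{sep}
\sum_{n\in\mathcal S}\frac{\tau^*(n)}n\gg e^{-2E''}(\log N)^{2-2\theta}L^{-3/2}.
\end{equation}

For each $n\in\mathcal S$ fix a set $\cD(n)$ of $\tau^*(n)$ divisors as in the definition. Consider all representations
$$a=a_0dp\in P_0,\qquad b=b_0(n/d)p'\in Q_0,$$
where $n\in\mathcal S$, $d\in\cD(n)$, $a_0$ is a squarefree divisor of $q'$ coprime to $q$, and $b_0$ is a squarefree divisor of $q$ coprime to $q'$. We have $\sum1/a_0\asymp e^{E''-E}$ and $\sum1/b_0\asymp e^{E''-E'}$. By the Siegel--Walfisz theorem and~\eqref{sep}, the number of representations is
$$\gg\frac{e^{E+E'}N^2}{(\log N)^2}\sum_{a_0,b_0}\frac1{a_0b_0}\sum_{n\in\mathcal S}\frac{\tau^*(n)}n\gg M(N).$$
Since $p,p'>\sqrt N$, the product $ab$ determines $a_0$, $b_0$, $n$ and $\{p,p'\}$. Once $p$ is chosen, the condition $a\in P_0$ determines $d\in\cD(n)$. So each product arises at most twice. Finally, $\omega(a)+\omega(b)\le\omega(n)+\omega(qq')+2\le(2\lambda_0+\eta)L$. By~\eqref{lost}, all but $o(M(N))$ of these pairs lie in $A\times B$, and therefore $|A\cdot B|\gg M(N)$.

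\subsection{Proof of Corollary~\ref{cor}}
For (a), let $k_i$ be the least integer with $\Pi_{k_i}(N)\le\alpha_iN$. We claim that $|A_1\cdots A_s|\gg\Pi_{k_1+\dots+k_s}(N^s)$. For $s=2$ this is Theorem~\ref{main}. If it holds for $s$, then Lemma~\ref{layers} gives $|A_1\cdots A_s|\ge\Pi_{k_1+\dots+k_s+C}(N^s)$ for a constant $C$. Theorem~\ref{main} with $N_1=N^s$ and $N_2=N$ then gives the claim for $s+1$. The matching upper bound is contained in Lemma~\ref{layers}, and the formula follows from~\eqref{quantile} by expanding $\phi$ at $s$.

For (b), let $k,l$ be as in~\eqref{both}. For $0\le j\le\sqrt L$ we have $U(k-j)\asymp N/\sqrt L$. Also $B(l)\gg\pi_l(N)\asymp U'(l)$. If $A(k-j)\ge N/\sqrt L$, then Proposition~\ref{key} gives $|A\cdot B|\gg e^{cj}m_N(\alpha,\beta)$. Take $j=\lceil C\log\Lambda\rceil$ with $C$ large; we may assume $j\le\sqrt L$, as otherwise the claim is trivial. Then $A(k-j)<N/\sqrt L$. Every layer has $O(N/\sqrt L)$ elements, so $A$ has $O(jN/\sqrt L)$ elements with $\omega<k$. Since $|A|\ge\Pi_k(N)$, it omits at most that many integers up to $N$ with $\omega\ge k$. We conclude by~\eqref{quantile}.

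\end{document}
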